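\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[headings]{fullpage}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,linkcolor=violet,citecolor=blue]{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sH}{\mathscr H}
\newcommand{\pit}{\pi_1^{\mathrm t}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\GL}{GL}
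\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Tr}{Tr}
\def\setminus{\smallsetminus}

\title{Pseudo-reflections and tame covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Riemann existence theorem in characteristic $p$ for tame covers of the generic pointed line whose local monodromies, with two exceptions, are pseudo-reflections. The group may be any finite linear group in characteristic other than $p$ with abelian Sylow $p$-subgroups. For a suitable system of loops, such a tuple of elements of order prime to $p$ occurs as monodromy precisely when its partial products also have order prime to $p$. We obtain (i) a formula for the corresponding Hurwitz numbers in characteristic $p$, with any number of branch points, (ii) a trace formula for covers of the generic elliptic curve, and (iii) a classification of the tame $\ell$-adic local systems of this type in every rank less than $p$. The proof places the branch points at distinct positions on a tropical line or circle. Wild ramification in this degeneration is measured by a piecewise linear function, and a balancing inequality prevents the function from having a positive maximum.
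\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a finite group. Tame $G$-covers
\[
Y\to (\PP^1,b_0,\ldots,b_{r+1})
\]
of a pointed line over an algebraically closed field are classified by homomorphisms to $G$ from the tame fundamental group of $U=\PP^1\setminus\{b_0,\ldots,b_{r+1}\}$. Over the complex numbers, the Riemann existence theorem identifies these homomorphisms with the tuples $(g_0,\ldots,g_{r+1})$ in $G$ of product $1$. In characteristic $p$ only some tuples occur, and the fundamental group depends on the position of the points~\cite{Tam}. We take the points to be generic. Two problems then present themselves.

\begin{enumerate}[(i)]
\item {\bf Existence.} Decide which tuples are the monodromy of a tame cover.
\item {\bf Enumeration.} Count the tame covers with local monodromy in given conjugacy classes. The result is called a \textit{$p$-Hurwitz number}.
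\end{enumerate}

When $p$ does not divide $|G|$, Grothendieck showed that both answers are the same as over $\CC$~\cite[Exp.~XIII]{SGA1}. Much less is known otherwise. Stable reduction gives good reduction criteria for three-point covers with cyclic Sylow $p$-subgroups~\cite{Obus,Ray99}, and counts of certain three- and four-point covers when $p^2\nmid|G|$~\cite{BW,Wew03}. Osserman solved the existence problem for pure-cycle covers of genus $0$ that have three branch points or all indices less than $p$~\cite{Oss}, and Bouw and Osserman computed the four-point pure-cycle numbers of genus $0$ and degree $p$~\cite{BO}. Rigid tuples are accessible through work of Katz~\cite{Katz90,Katz96}. For further existence results see~\cite{BBCL,BZ}.

A general source of covers is the smoothing of admissible covers of a nodal curve~\cite{HS,Sai,Wew99}. This bounds $p$-Hurwitz numbers from below. The bound need not be attained, because a tame cover can become inseparable as its branch points collide. The question of when this does not happen, that is, when covers have \textit{good degeneration}, is raised in~\cite[Section~1]{BO} and answered there for many of the four-point covers above.

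\subsection{Main results} We solve both problems, for any number of branch points, for covers with pseudo-reflection monodromy and abelian Sylow $p$-subgroups. An element $g$ of $\GL_n(F)$ is a \textit{pseudo-reflection} if $g-1$ has rank at most $1$; transvections are included. An element of a finite group is \textit{$p$-regular} if its order is prime to $p$. Our hypothesis on the group is the following.
\begin{equation}\label{eq:hyp}
\text{$G\subset \GL_n(F)$ is finite, $\operatorname{char}F\neq p$, and the Sylow $p$-subgroups of $G$ are abelian.}\tag{$\star$}
\end{equation}
The last condition is automatic for $n<p$, since a nonabelian $p$-group has no faithful representation of dimension less than $p$ over $F$. Thus \eqref{eq:hyp} holds for the finite linear, unitary, symplectic and orthogonal groups of dimension less than $p$ in characteristic other than $p$, and for the complex reflection groups of rank less than $p$. The Sylow subgroups are not required to be cyclic, and their order is unrestricted.

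Let $k=\overline\FF_p$. Fix compatible roots of unity in $k$ by reducing the numbers $e^{2\pi i/m}$, with $p\nmid m$, at a prime above $p$. Each tame inertia group then has a \textit{distinguished} generator. Let $r\geq 1$, and let $U$ be the geometric generic $(r+2)$-punctured line over $k$.

\begin{customthm}{A}\label{thm:A}
There are distinguished inertia generators $\gamma_0,\ldots,\gamma_{r+1}$ at the punctures, with product $1$ and topologically generating $\pit(U)$, that have the following property. Let $G$ satisfy \eqref{eq:hyp}, and let $g_0,\ldots,g_{r+1}\in G$ have product $1$, with $g_1,\ldots,g_r$ pseudo-reflections. Then $\gamma_i\mapsto g_i$ defines a continuous homomorphism $\pit(U)\to G$ if and only if $g_1,\ldots,g_r$ and the partial products
\[
g_0,\quad g_0g_1,\quad \ldots,\quad g_0g_1\cdots g_r
\]
are all $p$-regular.
\end{customthm}

The count of covers has a compact expression in terms of operators. For $p$-regular conjugacy classes $C_0,\ldots,C_{r+1}$, let $H^p(C_0,\ldots,C_{r+1})$ be the number of continuous homomorphisms $\pit(U)\to G$ sending the distinguished generators at $b_i$ into $C_i$, divided by $|G|$. This counts possibly disconnected covers, weighted by automorphisms. Define $H^p_{\mathrm{ell}}(C_1,\ldots,C_r)$ in the same way for the geometric generic $r$-pointed curve of genus $1$.

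Write $[C]\in\QQ[G]$ for the sum of the elements of $C$, and let $Z_\reg$ be the span of the $p$-regular class sums. Define
\[
M_C:Z_\reg\to Z_\reg
\]
by multiplying with $[C]$ and then deleting all terms that are not $p$-regular. Let $\langle z\rangle$ be the coefficient of the identity in $z\in \QQ[G]$.

\begin{customthm}{B}\label{thm:B}
Let $G$ satisfy \eqref{eq:hyp}. Let $C_0,\ldots,C_{r+1}$ be $p$-regular classes, of which $C_1,\ldots,C_r$ consist of pseudo-reflections. Then
\[
H^p(C_0,\ldots,C_{r+1})=\frac1{|G|}\big\langle [C_{r+1}]\cdot M_{C_r}\cdots M_{C_1}[C_0]\big\rangle,
\qquad
H^p_{\mathrm{ell}}(C_1,\ldots,C_r)=\Tr\big(M_{C_r}\cdots M_{C_1}\big).
\]
\end{customthm}

In Section~\ref{sec:examples} we evaluate the first formula for four-point covers with group $\GL_n(\FF_q)$, and derive a characteristic $p$ form of Deligne's recursion for factorizations of a Coxeter element.

The existence theorem extends to infinite monodromy groups. Let $\ell\neq p$ be a prime, and let $\mathcal O$ be the ring of integers of a finite extension of $\QQ_\ell$.

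\begin{customthm}{C}\label{thm:C}
Let $n<p$, and let $g_0,\ldots,g_{r+1}\in \GL_n(\mathcal O)$ have product $1$, with $g_1,\ldots,g_r$ pseudo-reflections. There is a tame $\mathcal O$-local system on $U$ with monodromy $g_i$ along $\gamma_i$ if and only if $g_1,\ldots,g_r$ and all the partial products $g_0\cdots g_i$ are $p$-regular modulo the maximal ideal of $\mathcal O$.
\end{customthm}

The sufficiency of these conditions comes from combining known tools, namely Katz's hypergeometric sheaves and the smoothing of admissible covers. Our main contribution is their necessity, which is a good degeneration theorem. We put $b_0=0$ and $b_{r+1}=\infty$, and give $b_1,\ldots,b_r$ distinct valuations. Inseparability of the limit is detected by the largest ramification break, a piecewise linear function on the tropical line joining $0$ to $\infty$. At a positive maximum of this function, each of the two directions along the line costs at least $1$ in a balancing formula. A single pseudo-reflection can repay at most $1$. The function therefore vanishes, and every cover has an admissible limit; see Theorem~\ref{thm:max}.

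\subsection{Further discussion and future directions} The theorems do not describe the whole tame fundamental group, and we comment on their two main restrictions.

The hypothesis on Sylow subgroups cannot be removed. Theorem~\ref{thm:B} fails for $\SL_2(\FF_3)$ in characteristic $2$, where $n=p$; see Section~\ref{sec:counter}. The hypothesis enters only through Proposition~\ref{prop:abelian}, which shows in particular that a positive break is never locally constant. For a general group one would need to count degenerations in which the largest break is constant along a segment. We have no formula for this contribution.

The base curve has genus $0$ or $1$ because its skeleton must have only two directions at each point, apart from those leading to $b_1,\ldots,b_r$. A totally degenerate curve of higher genus has components with three nodes. On such a component one meets the problem of three-point covers with arbitrary local monodromy, which our method does not address.

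\section{Swan conductors and piecewise linear functions}\label{sec:swan}

Swan conductors on nonarchimedean curves were introduced by Huber~\cite{Hub}, and their variation on discs and annuli was studied by Ramero and Bah~\cite{Bah20,Bah22,Ram}. A balancing formula for the closely related different function is due to Cohen, Temkin and Trushin~\cite{CTT}. The general properties in this section have counterparts in those papers. We derive them in the form that we need, which allows arbitrary vertices and branch points.

Let $K$ be the completed algebraic closure of $k(\!(\pi)\!)$, with $\val(K^\times)=\QQ$. Fix a prime $\ell\ne p$. Representations are finite dimensional over $\Lambda=\overline\FF_\ell$.

\subsection{Covers of analytic curves}\label{sec:covers} Let $f:Y\to X$ be a Galois cover of smooth connected projective $K$-curves, with group $G$. We write $G_y$ for the stabilizer of a point $y$ of the Berkovich curve $Y^\an$, and similarly for other stabilizers. If $y$ has type $2$ or $3$ and lies over $x$, then $G_y$ is the Galois group of the extension $\sH(y)/\sH(x)$ of completed residue fields. We recall the following standard facts.

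\smallskip\noindent
{\sc Skeleta.} Puncture $X$ at the branch points and $Y$ at their preimages. Any finite set of type $2$ points is contained in the vertex set of a skeleton of $X$ whose preimage is a skeleton of $Y$~\cite[Theorem~A]{ABBR}. The complement of the vertices is a union of open discs, annuli and punctured discs. Each piece in $Y^\an$ is a Galois cover of a piece of the same kind in $X^\an$. A cover of annuli with group $H$ multiplies lengths along the skeleton by $|H|$.

\smallskip\noindent
{\sc Points of type $3$.} Here the value group of $\sH(y)$ is $\QQ\oplus\ZZ\val(u)$ for some $u$, which we call a \textit{coordinate}. The elements of $\sH(y)$ are the convergent Laurent series in $u$, and monomials of different degrees have different valuations. A finite separable extension is a field of the same kind, and its degree equals the index of the value groups.

\smallskip\noindent
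{\sc Points of type $2$.} Here the value group is $\QQ$, and the residue field is the function field of a smooth projective $k$-curve $\overline Y_y$. Its closed points $\eta$ are the \textit{directions} at $y$. If a rational function $h$ is scaled to have valuation $0$ at $y$, the slope of $\val(h)$ along $\eta$ is $\ord_\eta\bar h$. The map $\overline Y_y/G_y\to\overline X_x$ is purely inseparable. In particular, the directions at $x$ are the $G_y$-orbits of directions at $y$.

\subsection{Displacement functions} We measure how far an automorphism is from the identity at a point $y$ of type $2$ or $3$.

\begin{definition}
The \textit{displacement} of $\sigma\in G_y$ is
\[
i_\sigma(y)=\inf_{h\in\sH(y)^\times}\val\left(\frac{\sigma h}{h}-1\right)\in[0,\infty].
\]
For $\sigma\notin G_y$ we set $i_\sigma(y)=0$. Let $I_y=\{\sigma: i_\sigma(y)>0\}$, and let $I_y^s=\{\sigma:i_\sigma(y)\geq s\}$ for $s>0$.
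\end{definition}

The displacement is the valuation of the operator $\sigma-1$, so $I_y$ and the $I_y^s$ are normal subgroups of $G_y$. The group $I_y$ is a $p$-group. Indeed, if $\sigma\in I_y$ and $p\nmid m$, then $1+\sigma+\cdots+\sigma^{m-1}$ is invertible, so $\sigma^m=1$ implies $\sigma=1$.

\begin{lemma}\label{lem:disp}
Let $\sigma\in G_y$ be nontrivial.
\begin{enumerate}[(i)]
\item If $y$ has type $3$ and $u$ is a coordinate, then $i_\sigma(y)=\val(\sigma u/u-1)$.
\item If $y$ has type $2$, then $\sigma\in I_y$ if and only if $\sigma$ acts trivially on $\overline Y_y$. In that case $i_\sigma(y)=\val(c)$ for some $c\in K^\times$, and $(\sigma-1)/c$ reduces to a nonzero rational vector field $D_\sigma$ on $\overline Y_y$.
\item If $y$ has type $2$, $\sigma$ fixes a direction $\eta$, and $u$ reduces to a uniformizer at $\eta$, then $i_\sigma(y)=\val(\sigma u/u-1)$.
\end{enumerate}
\end{lemma}

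\begin{proof}
For fixed $s\geq0$, the inequality $\val(\sigma h-h)\geq s+\val(h)$ is preserved by products, quotients and limits, and by sums whose valuation is the least valuation of a term. This proves (i).

If $\sigma$ acts nontrivially on $\overline Y_y$ then $i_\sigma(y)=0$. Suppose that it acts trivially, and choose $u$ with nonconstant reduction. By the stability theorem~\cite[Section~5.3.2]{BGR}, the field $\sH(y)$ has a finite orthonormal basis $e_1,\ldots,e_m$ over the closure of $K(u)$. The least of the numbers $\val(\sigma u-u)$ and $\val(\sigma e_j-e_j)$ is a positive rational, and by the first paragraph it equals $i_\sigma(y)$. The identity $\sigma(ab)-ab=\sigma(a)(\sigma b-b)+(\sigma a-a)b$ shows that $(\sigma-1)/c$ reduces to a derivation. It is nonzero because the infimum is attained. This proves (ii).

In (iii), a nontrivial automorphism of $\overline Y_y$ fixing $\eta$ moves $\bar u$, so both sides vanish when $\sigma\notin I_y$. When $\sigma\in I_y$, the claim follows from $D_\sigma\bar u\neq0$.
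\end{proof}

By the lemma, the functions $i_\sigma$ are continuous and piecewise linear along paths, with rational coefficients. They are linear on each edge of a skeleton as in Section~\ref{sec:covers}. To see this, note that a nontrivial $\sigma$ stabilizing an annulus of that decomposition fixes none of its $K$-points, so $\sigma u/u-1$ is invertible for a coordinate $u$ on the annulus.

Let $\eta$ be a direction at a type $2$ point $y$. Nearby type $3$ points $y'$ along $\eta$ have stabilizer $G_\eta$. The reduction of $\sigma u/u$ defines a homomorphism $G_\eta\to k^\times$ with kernel $P_\eta=I_{y'}$. Therefore
\begin{equation}\label{eq:semidirect}
G_\eta=P_\eta\rtimes T_\eta,\qquad\text{with $P_\eta$ a $p$-group and $T_\eta$ cyclic of order prime to $p$.}
\end{equation}
For $1\ne\sigma\in G_\eta$, the slope of $i_\sigma$ along $\eta$ is
\begin{equation}\label{eq:m}
m_\sigma(\eta)=\begin{cases}\ord_\eta(D_\sigma)-1&\text{if }\sigma\in I_y,\\ \ord_\eta(\sigma\bar u/\bar u-1)&\text{if }\sigma\notin I_y.\end{cases}
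\end{equation}
It vanishes unless $\sigma\in P_\eta$. Taking the degree of $D_\sigma$ gives a balancing condition, corrected by the anticanonical degree:
\begin{equation}\label{eq:balance}
\sum_\eta\big(m_\sigma(\eta)+1\big)=2-2g(\overline Y_y)\qquad\text{for }1\ne\sigma\in I_y.
\end{equation}

\subsection{Conductors and breaks} A representation $E$ of the $p$-group $I_y$ is semisimple and lifts to characteristic $0$. Let $\chi_E$ be its Brauer character.

\begin{definition}
The \textit{Swan conductor} of $E$ at $y$ is
\[
\Sw_E(y)=\sum_{1\neq\sigma\in I_y}i_\sigma(y)\big(\dim E-\chi_E(\sigma)\big)=\int_0^\infty|I_y^s|\codim E^{I_y^s}\,ds.
\]
Let $s_E$ be the largest displacement of an element acting nontrivially on $E$, or $0$ if there is none. The \textit{largest break} of $E$ is
\[
\beta_E(y)=\int_0^{s_E}|I^s_y|\,ds=\sum_{\sigma\in G}\min\big(i_\sigma(y),s_E\big).
\]
\end{definition}

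If $E$ is irreducible, each $E^{I_y^s}$ is $0$ or $E$, so $\Sw_E=\beta_E\dim E$. The \textit{breaks} of a general $E$ are the values of $\beta$ on its irreducible summands, counted with their dimensions. Their sum is $\Sw_E$ and their maximum is $\beta_E$. They are all positive exactly when $E^{I_y}=0$.

If $E$ is irreducible and $\beta_E>\beta_{E'}$, then $I_y^{s_E}$ acts trivially on $E'$ and without invariants on $E$, while $I_y^s$ acts trivially on both for $s>s_E$. Hence
\begin{equation}\label{eq:tensor}
\text{all breaks of $E\otimes E'$ are equal to $\beta_E$.}
\end{equation}

For a representation $E$ of $G$, the functions $\Sw_E$ and $\beta_E$ are $G$-invariant, and we regard them as functions on $X^\an$. They are continuous and piecewise linear along paths, with rational coefficients. If $E$ is only a representation of $G_y$, with $y$ of type $2$ over $x$, they are still defined on a short segment in each direction $\xi$ at $x$. For $\eta$ over $\xi$, the slope in the metric of $X^\an$ is
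\begin{equation}\label{eq:slope}
\partial_\xi\Sw_E=\frac1{|G_\eta|}\sum_{1\ne\sigma\in P_\eta}m_\sigma(\eta)\big(\dim E-\chi_E(\sigma)\big).
\end{equation}

\begin{lemma}\label{lem:herbrand}
For a representation $E$ of $G_y$, the numbers $\Sw_E$ and $\beta_E$ do not change when $Y$ is replaced by a larger Galois cover of $X$.
\end{lemma}

\begin{proof}
By continuity we may assume that $y$ has type $3$. We follow the classical argument~\cite[Chapter~IV, Proposition~3]{Ser}. Let $\tilde y$ lie over $y$, let $H$ be the Galois group of $\sH(\tilde y)/\sH(y)$, of order $d$, and let $u$ be a coordinate at $\tilde y$. Write
\[
\prod_{\tau\in H}(z-\tau u)=z^d+\sum_{j<d}a_jz^j,\qquad a_j\in\sH(y).
\]
Then $\val(a_ju^j)\geq d\val(u)$, with equality for $j=0$, and $a_0$ is a coordinate at $y$. For a lift $\tilde\sigma$ of a nontrivial $\sigma\in G_y$ we have
\[
\prod_{\tau\in H}(u-\tilde\sigma\tau u)=\sum_{j<d}(\sigma a_j-a_j)u^j.
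\]
The nonzero terms on the right have distinct valuations. Each is at least $i_\sigma(y)+d\val(u)$, with equality for $j=0$. Therefore $i_\sigma(y)=\sum_\tau i_{\tilde\sigma\tau}(\tilde y)$. Since $I_{\tilde y}$ surjects onto $I_y$, every irreducible representation of $I_y$ stays irreducible and keeps its Swan conductor. The lemma follows.
\end{proof}

\subsection{Abelian inertia} At a point of type $3$, the slope of a function with rational coefficients can be read from its value modulo $\QQ$. We use this to control slopes when $I_y$ is abelian.

\begin{lemma}\label{lem:character}
Let $M$ be the completed residue field at a point of type $3$, and let $\chi$ be a nontrivial Galois character of $M$ of $p$-power order. Then $\beta_\chi$ lies in $\val(M^\times)\setminus\QQ$.
\end{lemma}

\begin{proof}
Let $t$ be a coordinate. Call a monomial $w=ct^j$ \textit{reduced} if $p\nmid j$ and $\val(w)<0$. By Artin--Schreier--Witt theory, the characters of order dividing $p^a$ form the group $W_a(M)/(\mathsf F-1)$, where $\mathsf F$ is Frobenius. For $1\le e\leq a$, let $\chi_{e,w}$ be the character of $\mathsf V^{a-e}[w]$, where $\mathsf V$ is Verschiebung.

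The image of $z\mapsto z^p-z$ on $M$ contains $K$ and all elements of positive valuation. Modulo this image, $ct^{pj}$ is equivalent to $c^{1/p}t^j$. Each element of $M$ is thus equivalent to a finite sum of reduced monomials of distinct degrees. Apply this to the first component of a Witt vector, subtract the Teichm\"uller lifts of the monomials, and continue with the next component. We find that $\chi$ is a finite product of characters $\chi_{e,ct^j}$, with reduced monomials and with the pairs $(e,j)$ distinct.

The character $\chi_{e,w}$ comes from the local field $k(\!(1/w)\!)\subset M$. There it defines a totally ramified extension $k(\!(u_0)\!)$ of degree $p^e$, and its classical Swan conductor is $p^{e-1}$~\cite{Bry}. Since $p\nmid j$, the number $\val(u_0)=-\val(w)/p^e$ has order $p^e$ modulo $\val(M^\times)$. Hence $M(u_0)/M$ has the same Galois group, and has a coordinate $u=u_0^mt^{m'}$ with $p\nmid m$. By Lemma~\ref{lem:disp}(i) we have $i_\sigma=\val(\sigma u_0/u_0-1)$, and so
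\[
\beta_{\chi_{e,w}}=-p^{e-1}\val(w)\equiv-p^{e-1}j\val(t)\pmod\QQ.
\]
These classes are nonzero, and are distinct for distinct pairs $(e,j)$. By \eqref{eq:tensor} and Lemma~\ref{lem:herbrand}, the break of $\chi$ is the largest break among its factors.
\end{proof}

\begin{proposition}\label{prop:abelian}
Let $y$ be a point of type $3$ over $x$ with $I_y$ abelian, and let $E$ be a representation of $G_y$. Every positive break of $E$ is irrational, and the slope of $\Sw_E$ at $x$ is an integer.
\end{proposition}

\begin{proof}
Write $G_y=I_y\rtimes T$ as in \eqref{eq:semidirect}. The restriction of $E$ to $I_y$ is a sum of $T$-orbits of characters. Let $\chi\neq1$ be one of these characters, with stabilizer $T_\chi$. Extend it to $I_y\rtimes T_\chi$ by letting $T_\chi$ act trivially. The fixed field $M$ of this subgroup has degree $[T:T_\chi]$ over $\sH(x)$, and the break of $\chi$ is the same over either field. By Lemma~\ref{lem:character}, $\beta_\chi$ is an irrational element of $\val(M^\times)$. The orbit of $\chi$ contributes $[T:T_\chi]\beta_\chi$ to $\Sw_E(y)$, and this lies in $\val(\sH(x)^\times)$.

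If $s$ is the distance from $x$ to a nearby point of type $2$, this value group is $\QQ\oplus\ZZ s$. Since $\Sw_E$ is linear in $s$ with rational coefficients, its slope is an integer.
\end{proof}

\subsection{The balancing inequality} Let $y$ be a point of type $2$ over $x$, and let $E$ be a representation of $G_y$. For a direction $\xi$ at $x$ and a direction $\eta$ over it, put
\[
a_\xi(E)=\partial_\xi\Sw_E+\codim E^{G_\eta}.
\]
By \eqref{eq:slope},
\begin{equation}\label{eq:generic}
a_\xi(E)=0\quad\text{if $G_\eta=I_y$ and $m_\sigma(\eta)=-1$ for all $1\neq\sigma\in I_y$.}
\end{equation}
By \eqref{eq:m}, these conditions hold for all but finitely many directions. We write $E_{G_y}$ for the space of coinvariants.

\begin{proposition}\label{prop:balance}
If $\overline X_x$ is rational, then
\[
\sum_\xi a_\xi(E)\geq 2\dim E-\dim E^{G_y}-\dim E_{G_y}.
\]
\end{proposition}

\begin{proof}
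Put $I=I_y$ and $\overline G=G_y/I$. The curve $\overline Y_y/\overline G$ is rational. The subrepresentation $E^I$ is a direct summand and both sides are additive, so there are two cases to consider.

Suppose that $E^I=E$. Then $E$ defines a local system on an open subset $j:V_0\hookrightarrow\overline Y_y/\overline G$. By \eqref{eq:m} and \eqref{eq:slope}, $a_\xi(E)$ is its classical Artin conductor at $\xi$. The Grothendieck--Ogg--Shafarevich formula~\cite{Ray65} gives
\[
\sum_\xi a_\xi(E)=2\dim E-h^0(j_*E)+h^1(j_*E)-h^2(j_*E).
\]
Since $h^0=\dim E^{G_y}$ and $h^2=\dim E_{G_y}$, the inequality follows.

Suppose that $E^I=0$. Let $S$ be a finite set of directions at $x$ outside of which the conditions in \eqref{eq:generic} hold, and let $\widetilde S$ be its preimage. By \eqref{eq:slope},
\[
|G_y|\sum_{\xi\in S}\partial_\xi\Sw_E=\sum_{\eta\in\widetilde S}\ \sum_{1\ne\sigma\in P_\eta}m_\sigma(\eta)\big(\dim E-\chi_E(\sigma)\big).
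\]
For $1\ne\sigma\in I$, the sum of $m_\sigma(\eta)$ over $\widetilde S$ is $2-2g(\overline Y_y)-|\widetilde S|$ by \eqref{eq:balance}. For $\sigma\notin I$, the number $m_\sigma(\eta)$ depends only on the image $\bar\sigma\in\overline G$. Moreover, $\chi_E$ sums to zero over each coset of $I$ in $P_\eta$. The right hand side is therefore
\[
|I|\dim E\cdot\Big(2-2g(\overline Y_y)-|\widetilde S|+\sum_{\eta\in\widetilde S}\ \sum_{1\neq\bar\sigma\in\overline G_\eta}m_{\bar\sigma}(\eta)\Big).
\]
By the Riemann--Hurwitz formula for $\overline Y_y\to\overline Y_y/\overline G$, the bracket equals $|\overline G|(2-|S|)$. Each $E^{G_\eta}$ is zero, so $\sum_\xi a_\xi(E)=(2-|S|)\dim E+|S|\dim E=2\dim E$.
\end{proof}

Summing these inequalities over a tree bounds the contribution of a disc in terms of the branch points that it contains. For a branch point $b$, let $G_b$ be the stabilizer of a point above it.

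\begin{proposition}\label{prop:disc}
Let $E$ be a representation of $G$. Let $\xi$ be a direction at a type $2$ point $x$ which leads into an open disc $D$, a component of $X^\an\setminus\{x\}$. If $f$ is tamely ramified at the branch points in $D$, then
\[
a_\xi(E)\leq\sum_{b\in D}\codim E^{G_b}.
\]
\end{proposition}

\begin{proof}
Choose a skeleton as in Section~\ref{sec:covers} having $x$ as a vertex. We induct on the number of its vertices in $D$. Let $\eta$ be a direction over $\xi$, based at $y$.

Suppose that $D$ does not meet the skeleton. Then $\eta$ leads into an open disc, with coordinate $u$, in which no nontrivial $\sigma\in G_\eta$ fixes a $K$-point. The function $\sigma u-u$ is invertible, so it has constant valuation. Thus $i_\sigma=\val(\sigma u-u)-\val(u)$ has slope $-1$ along $\eta$. As $i_\sigma$ is nonnegative, this forces $\sigma\in I_y$, and $a_\xi(E)=0$ by \eqref{eq:generic}.

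Suppose next that $D$ contains no vertex and one branch point $b$. Then $G_\eta=G_b$ has order prime to $p$, and $a_\xi(E)=\codim E^{G_b}$.

In the remaining case, $\xi$ points along an edge to a vertex $x'\in D$. Let $\xi'$ be the direction at $x'$ pointing back, and let $y'$ be the other end of the edge along $\eta$. The function $\Sw_E$ is linear on the edge, so
\[
a_\xi(E)+a_{\xi'}(E)=2\codim E^{G_\eta}.
\]
By \eqref{eq:semidirect} we have $\dim E_{G_\eta}=\dim E^{G_\eta}$. Since $G_\eta\subset G_{y'}$, Proposition~\ref{prop:balance} at $x'$ gives
\[
a_{\xi'}(E)+\sum_{\zeta\neq\xi'}a_\zeta(E)\geq2\codim E^{G_\eta}.
\]
Hence $a_\xi(E)\leq\sum_{\zeta\ne\xi'}a_\zeta(E)$. The directions $\zeta$ lead into disjoint discs in $D$ with fewer vertices, and the induction hypothesis completes the proof.
\end{proof}

\section{Good degeneration}\label{sec:max}

In this section we prove that a cover with pseudo-reflection monodromy stays separable when its branch points have distinct tropicalizations.

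\subsection{Tropical lines and circles} We consider two kinds of base curve $X$, each with a distinguished subgraph $\Sigma\subset X^\an$.
\begin{enumerate}[(i)]
\item $X=\PP^1$, and $\Sigma$ is the open line joining $0$ to $\infty$.
\item $X$ is a Tate curve $\mathbb G_m/q^\ZZ$, and $\Sigma$ is its skeleton, a circle.
\end{enumerate}
A type $2$ point $x\in\Sigma$ has rational residue curve. It has two directions $\xi_+$ and $\xi_-$ along $\Sigma$, and every other direction leads into an open disc. A point $b\in K^\times$ lies in a disc attached at the point of $\Sigma$ with coordinate $\val(b)$, taken modulo $\val(q)$ in case (ii). We call that point the \textit{tropicalization} of $b$.

\begin{theorem}\label{thm:max}
Let $b_1,\ldots,b_r$ have distinct tropicalizations. Let $Y\to X$ be a connected tame $G$-cover, unbranched away from the $b_i$ and, in case (i), from $0$ and $\infty$. Suppose that $G$ has abelian Sylow $p$-subgroups, and a faithful representation $V$ with $\codim V^{G_{b_i}}\leq 1$ for all $i$. Then $I_y=1$ for every point $y$ over $\Sigma$.
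\end{theorem}

The breaks of $V$ can move in different directions along $\Sigma$, and $\Sw_V$ records only their sum. We isolate the largest ones by a rank one twist. This device is familiar from $p$-adic differential equations; see~\cite[Chapter~11]{Ked} for the analogous theory of radii of convergence.

\subsection{Proof of Theorem~\ref{thm:max}} Since $V$ is faithful, it suffices to show that $\beta_V$ vanishes on $\Sigma$. Suppose that it does not. In case (i) it vanishes near $0$ and $\infty$, because the cover is tame there. In both cases it therefore attains a positive maximum $\beta$ on $\Sigma$. The function has rational coefficients, so $\beta$ is rational and is attained at a point $x$ of type $2$. Choose $y$ over $x$.

\subsubsection{The part of largest break} The subgroup $I_y^{s_V}$ is a normal $p$-subgroup of $G_y$. There is thus a decomposition of $G_y$-representations
\[
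V=W\oplus W',
\]
where $W'$ is the space of invariants of this subgroup and $W\neq0$. At $x$, all breaks of $W$ equal $\beta$, and $\beta_{W'}<\beta$.

Let $x'\in\Sigma$ be a point of type $3$ near $x$. Each break of $W$ at $x'$ is a break of $V$, so is at most $\beta$. The groups $I_{y'}$ over $x'$ are abelian, and by Proposition~\ref{prop:abelian} no break equals the positive rational number $\beta$. Thus $\Sw_W(x')<\Sw_W(x)$. The slopes are integers by the same proposition, and hence
\begin{equation}\label{eq:drop}
\partial_{\xi_+}\Sw_W\leq-1,\qquad\partial_{\xi_-}\Sw_W\leq-1.
\end{equation}

\subsubsection{The twist} Choose a rational function $t$ on $X$, without poles in the discs attached at $x$, such that $\val(t)$ vanishes at $x$ and is linear of slope $\pm1$ on $\Sigma$ near $x$. In case (i), take a multiple of the standard coordinate. In case (ii), let $s$ be a coordinate of $x$ and let $\epsilon>0$ be small and rational. Choose $z_1,\ldots,z_4\in K^\times$ with $z_1z_4=z_2z_3$ and with valuations $s-\epsilon$, $s+\epsilon$, $s+2\epsilon$, $s+4\epsilon$. A suitably scaled function with divisor $(z_1)-(z_2)-(z_3)+(z_4)$ then has the required properties.

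Choose $\lambda\in K^\times$ with
\[
\beta_{W'}(x)<-\val(\lambda)<\beta,
\]
and let $L$ be a nontrivial character of the Artin--Schreier cover $z^p-z=\lambda t$ of $X$. We regard
\[
E=V\otimes L
\]
as a representation of the Galois group of the compositum of this cover with $Y$. By Lemma~\ref{lem:herbrand}, the conductors and largest breaks of $W$ and $W'$ are unaffected by passing to the compositum.

The calculation in Lemma~\ref{lem:character}, together with continuity, gives $\beta_L=-\val(\lambda t)$ on $\Sigma$ near $x$. Near $x$, all breaks of $W$ are close to $\beta$, since both their maximum and their average are. So at $x$ and on a neighbourhood of it in $\Sigma$, the number $\beta_L$ is smaller than every break of $W$ and larger than every break of $W'$. By \eqref{eq:tensor}, all breaks of $E$ are positive there, and
\[
\Sw_E=\Sw_W+\beta_L\dim W'.
\]
The slopes of $\beta_L$ along $\xi_+$ and $\xi_-$ are opposite. From \eqref{eq:drop} we obtain
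\begin{equation}\label{eq:line}
a_{\xi_+}(E)+a_{\xi_-}(E)=2\dim E+\partial_{\xi_+}\Sw_W+\partial_{\xi_-}\Sw_W\leq2\dim E-2.
\end{equation}

\subsubsection{Balancing at the maximum} The Artin--Schreier cover is \'etale over the discs attached at $x$. Over these discs the compositum is therefore tame, and $E$ has the same local monodromy as $V$. Together, the discs contain at most one of the points $b_i$. Proposition~\ref{prop:disc} gives
\begin{equation}\label{eq:discs}
\sum_{\xi\neq\xi_\pm}a_\xi(E)\leq1.
\end{equation}
Adding \eqref{eq:line} and \eqref{eq:discs}, we find $\sum_\xi a_\xi(E)\leq2\dim E-1$. On the other hand, the breaks of $E$ at $x$ are positive, so $E$ has neither invariants nor coinvariants under the stabilizer of a point over $x$. Proposition~\ref{prop:balance} then gives $\sum_\xi a_\xi(E)\geq2\dim E$. This contradiction proves the theorem.\qed

\section{Monodromy of generic covers}\label{sec:monodromy}

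We now translate Theorem~\ref{thm:max} into group theory. The first subsection recalls the specialization theory of fundamental groups, and the second treats covers with three branch points. The remaining subsections assemble these into the main theorems. All homomorphisms of profinite groups are continuous.

We may assume in \eqref{eq:hyp} that $F=\overline\FF_\ell$ with $\ell\ne p$. Indeed, take the subring of $F$ generated by the matrix entries of $G$, invert $p$ and one nonzero entry of $g-1$ for each $g\ne1$, and reduce modulo a maximal ideal. The resulting representation is faithful, and pseudo-reflections remain pseudo-reflections.

\subsection{Specialization} Let $U$ be a punctured line over an algebraically closed field of characteristic $p$. A lift of $U$ to characteristic $0$ gives Grothendieck's surjection $\Phi\to\pit(U)$, where $\Phi$ is the geometric fundamental group of the lift, a free profinite group~\cite[Exp.~XIII]{SGA1}.

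\begin{lemma}\label{lem:extension}
Let $\varphi:\Phi\to G$ be a homomorphism to a profinite group, and let $Q\subset G$ be an open normal pro-$\ell$ subgroup. If $\Phi\to G/Q$ factors through $\pit(U)$, then so does $\varphi$.
\end{lemma}

\begin{proof}
The group $N=\varphi^{-1}(Q)$ is the preimage of an open subgroup $N'\subset\pit(U)$. The latter is the tame fundamental group of a tame cover of $U$, and $N\to N'$ is the specialization map for the lift of that cover. It is an isomorphism on maximal prime-to-$p$ quotients~\cite[Exp.~XIII, Section~2]{SGA1}. Its kernel, which is also the kernel of $\Phi\to\pit(U)$, therefore has trivial image in $Q$.
\end{proof}

Next let $\mathcal X$ be a stable pointed curve over a complete discrete valuation ring with algebraically closed residue field. Assume that the generic fiber is smooth, and let $U$ be its geometric fiber with the marked points removed. The dual graph of the special fiber carries a graph of groups. A vertex carries the tame fundamental group of its normalized component, punctured at the special points. An edge identifies the distinguished inertia generator on one branch of a node with the inverse of that on the other branch. Let $\Pi$ be the profinite fundamental group of this graph of groups.

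\begin{proposition}[\cite{Sai,Wew99}; see also {\cite[Theorem~7.6]{Ill}}]\label{prop:sp}
The group $\Pi$ classifies tame admissible covers of the special fiber. There is a surjection $\pit(U)\to\Pi$, compatible with inertia at the marked points. A finite quotient of $\pit(U)$ factors through $\Pi$ if, after a finite extension of the base, the corresponding cover is unramified at the generic points of the special fiber. In residue characteristic $0$ the surjection is an isomorphism.
\end{proposition}

Here admissible covers are taken together with their gluing data at the nodes, and the criterion for factoring through $\Pi$ is logarithmic purity.

\subsection{Three branch points} Let $\Delta=\pit(\PP^1_k\setminus\{0,1,\infty\})$. Specializing the standard complex loops gives distinguished inertia generators $\delta_0,\delta_1,\delta_\infty$ with product $1$. We need Levelt's rigidity lemma~\cite[Section~3]{BH}, whose proof works over any field.

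\begin{lemma}\label{lem:levelt}
Let $A$ and $B$ be invertible $n\times n$ matrices with $n\geq2$ and $A-B$ of rank $1$. If their characteristic polynomials are coprime, then they are simultaneously conjugate to the companion matrices of these polynomials. Otherwise they have a common proper nonzero invariant subspace over the algebraic closure.
\end{lemma}

\begin{proof}
Let $N=\ker(A-B)$. Choose $e\ne0$ with $e,Ae,\ldots,A^{n-2}e\in N$, so that $A^je=B^je$ for $j<n$. If these $n$ vectors were dependent, they would span an invariant subspace on which $A=B$. In the coprime case they therefore form a basis, in which both matrices are companion matrices.

Now let $\mu$ be a common eigenvalue. If $A-\mu$ is not injective on $N$, there is a common eigenvector. If it is injective, the hyperplane $(A-\mu)N=(B-\mu)N$ is the image of both $A-\mu$ and $B-\mu$, and so is invariant.
\end{proof}

\begin{proposition}\label{prop:three}
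Let $h,g\in\GL_n(\overline\FF_\ell)$, with $g$ a pseudo-reflection. There is a homomorphism $\Delta\to\langle h,g\rangle$ with $\delta_0\mapsto h$ and $\delta_1\mapsto g$ if and only if $h$, $g$ and $hg$ are $p$-regular.
\end{proposition}

\begin{proof}
The condition is necessary because tame inertia has pro-order prime to $p$. Assume that it holds. The case $n=1$ is Kummer theory.

Suppose that $n\ge2$ and that $\langle h,g\rangle$ is irreducible. Then $g\neq 1$, and by Lemma~\ref{lem:levelt} the matrices $h$ and $hg$ have no common eigenvalue. The Teichm\"uller lifts of their eigenvalues form two disjoint lists of $n$ roots of unity of order prime to $p$. For any two such lists, Katz's hypergeometric sheaf of type $(n,n)$ gives a representation $\Delta\to\GL_n(\overline\QQ_\ell)$ in which $\delta_1$ is a pseudo-reflection, and in which $\delta_0$ and $\delta_\infty^{-1}=\delta_0\delta_1$ have the given eigenvalues~\cite[Theorem~8.4.2]{Katz90}. Reduce an invariant lattice modulo the maximal ideal. By Lemma~\ref{lem:levelt}, the images of $\delta_0$ and $\delta_0\delta_1$ are simultaneously conjugate to $h$ and $hg$.

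In general, these two cases apply to each composition factor of the representation. They give the required homomorphism to $\langle h,g\rangle/Q$, where $Q$ is the subgroup acting trivially on all composition factors. The group $Q$ is unipotent, hence an $\ell$-group, and Lemma~\ref{lem:extension} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:proofA} Choose $b_1,\ldots,b_r\in k(\!(\pi)\!)^\times$, algebraically independent over $k$, with $\val(b_1)>\cdots>\val(b_r)$. This is possible because $k$ is countable. Set $b_0=0$ and $b_{r+1}=\infty$. The tame fundamental group is invariant under extension of algebraically closed fields, so we may take $U=\PP^1_K\setminus\{b_0,\ldots,b_{r+1}\}$.

\subsubsection{The generators} The special fiber of the stable model is a chain of $r$ lines, each with three special points. The group $\Pi$ is the profinite amalgam of $r$ copies $\Delta^{(1)},\ldots,\Delta^{(r)}$ of $\Delta$ under the relations
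\begin{equation}\label{eq:amalgam}
\delta_0^{(i+1)}=\big(\delta_\infty^{(i)}\big)^{-1}=\delta_0^{(i)}\delta_1^{(i)}.
\end{equation}
It is generated by the elements
\begin{equation}\label{eq:gens}
\delta_0^{(1)},\ \delta_1^{(1)},\ \delta_1^{(2)},\ \ldots,\ \delta_1^{(r)},\ \delta_\infty^{(r)},
\end{equation}
whose product is $1$. We lift these elements to $\pit(U)$.

Write each of $b_1,\ldots,b_r$ as a power of $\pi$ times a unit, and lift the units to $W(k)[\![\pi]\!]$. This lifts the stable model to a family which is smooth where $\pi\neq0$ and is a chain of lines where $\pi=0$. Its four geometric fibers give a square of specialization maps
\[
\begin{tikzcd}
\Phi\arrow{r}{\sim}\arrow{d}&\Pi_0\arrow{d}\\
\pit(U)\arrow{r}&\Pi,
\end{tikzcd}
\]
with the top row in characteristic $0$. The square commutes for compatible choices of paths. Indeed, an admissible cover of the closed fiber deforms uniquely over some $W(k)[\![\pi^{1/m}]\!]$ with $p\nmid m$~\cite{Wew99}, and both composites correspond to restricting this deformation to the generic fiber.

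The group $\Pi_0$ is the amalgam \eqref{eq:amalgam} of free profinite groups, and $\Pi_0\to\Pi$ is specialization on each vertex group. Take the elements \eqref{eq:gens} in $\Pi_0\cong\Phi$, and let $\gamma_0,\ldots,\gamma_{r+1}$ be their images in $\pit(U)$. They are distinguished inertia generators, have product $1$, and generate $\pit(U)$. They map to the elements \eqref{eq:gens} of $\Pi$.

\subsubsection{Admissible covers} Put $h_i=g_0\cdots g_i$. By \eqref{eq:amalgam}, a homomorphism $\Pi\to G$ sending \eqref{eq:gens} to $g_0,\ldots,g_{r+1}$ exists if and only if, for each $1\leq i\leq r$, there is a homomorphism $\Delta\to G$ with $\delta_0\mapsto h_{i-1}$ and $\delta_1\mapsto g_i$. By Proposition~\ref{prop:three}, this holds exactly when $g_1,\ldots,g_r$ and $h_0,\ldots,h_r$ are $p$-regular. The condition in the theorem is therefore sufficient.

\subsubsection{All covers are admissible} Suppose that $\gamma_i\mapsto g_i$ defines a homomorphism $\varphi:\pit(U)\to G$. It remains to show that $\varphi$ factors through $\Pi$. Hypothesis \eqref{eq:hyp} passes to subgroups, so we may assume that $\varphi$ is surjective. Let $Y\to\PP^1_K$ be the corresponding cover. It is defined over a finite extension $K'$ of $k(\!(\pi)\!)$.

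The components of the special fiber correspond to type $2$ points of $\Sigma$. By Theorem~\ref{thm:max} and Lemma~\ref{lem:disp}(ii), for each $y$ over one of these points, $G_y$ acts faithfully on the residue field of $\sH(y)$. Finitely many functions on $Y$ suffice to distinguish the points $y$ and to exhibit these faithful actions. By approximation, we may take them to be defined over $K'$, after enlarging that field. The inertia groups of $Y_{K'}\to\PP^1_{K'}$ at the generic points of the special fiber are then trivial, so the cover is unramified there. By Proposition~\ref{prop:sp}, $\varphi$ factors through $\Pi$.\qed

\begin{remark}
Algebraic independence was used only to identify $U$ with the generic punctured line. The theorem holds for any $b_1,\ldots,b_r\in k(\!(\pi)\!)^\times$ with strictly decreasing valuations. The proof of sufficiency did not use the hypothesis on Sylow subgroups.
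\end{remark}

\subsection{Proof of Theorem~\ref{thm:B}} The element $M_{C_r}\cdots M_{C_1}[C_0]$ is the sum of $g_0\cdots g_r$ over all tuples with $g_i\in C_i$ whose partial products are $p$-regular. The first formula thus follows from Theorem~\ref{thm:A}.

For the second, take the Tate curve with $q=\pi^r$, and mark points $b_i\in k(\!(\pi)\!)^\times$ with $b_1=1$ and $\val(b_i)=i-1$. The $j$-invariant is transcendental over $k$. Choosing $b_2,\ldots,b_r$ successively outside countable sets, we obtain the generic $r$-pointed curve of genus $1$. Its stable reduction is a cycle of $r$ lines. As in Section~\ref{sec:proofA}, Theorem~\ref{thm:max} shows that every homomorphism that we are counting factors through $\Pi$.

The group $\Pi$ is now obtained from the amalgam \eqref{eq:amalgam} by adjoining an element that conjugates $\delta_0^{(1)}$ to $\delta_0^{(r)}\delta_1^{(r)}$. By Proposition~\ref{prop:three}, the homomorphisms correspond to tuples $(z,g_0,g_1,\ldots,g_r)$ in $G$ such that $g_i\in C_i$ for $i\geq1$, all products $g_0\cdots g_i$ are $p$-regular, and
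\[
zg_0z^{-1}=g_0g_1\cdots g_r.
\]
Fix the class $C$ of $g_0$. The number of allowed $(g_0,\ldots,g_r)$ with product in $C$ is $|C|$ times the diagonal entry of $M_{C_r}\cdots M_{C_1}$ at $[C]$. For each of them there are $|G|/|C|$ choices of $z$. Summing over $C$ and dividing by $|G|$ gives the trace.\qed

\subsection{Proof of Theorem~\ref{thm:C}} The tuple defines a homomorphism from the free profinite group $\Phi$ of Section~\ref{sec:proofA} to $\GL_n(\mathcal O)$. The kernel of reduction modulo the maximal ideal is an open normal pro-$\ell$ subgroup. By Lemma~\ref{lem:extension}, the homomorphism factors through $\pit(U)$ if and only if its reduction does. Since $n<p$, the image of the reduction satisfies \eqref{eq:hyp}, and Theorem~\ref{thm:A} applies.\qed

\section{Examples of $p$-Hurwitz numbers}\label{sec:examples}

\subsection{General linear groups} Let $G=\GL_n(\FF_q)$, where $q$ is a prime power prime to $p$ and $2\leq n<p$. Let $C_0,\ldots,C_3$ be $p$-regular classes, with determinants $d_0,\ldots,d_3$ of product $1$. Suppose that $C_0$ and $C_3$ have irreducible characteristic polynomials, and that $C_1$ and $C_2$ consist of pseudo-reflections with $d_1,d_2\neq1$.

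\begin{proposition}
We have
\[
H^p(C_0,C_1,C_2,C_3)=\frac1{(q-1)^2}\sum_P\big|(\FF_q[z]/P)^\times\big|,
\]
where $P$ runs over the monic polynomials of degree $n$ with $P(0)=(-1)^nd_0d_1$, all of whose roots have multiplicative order prime to $p$.
\end{proposition}

\begin{proof}
Let $P$ be the characteristic polynomial of $h=g_0g_1$. The element $h$ is $p$-regular exactly when the roots of $P$ have order prime to $p$. Comparing determinants shows that $P$ differs from the characteristic polynomials of $g_0$ and $g_3^{-1}$, so it is coprime to both. By Lemma~\ref{lem:levelt}, $h$ is conjugate to the companion matrix of $P$, and its centralizer is $Z=(\FF_q[z]/P)^\times$.

By the same lemma, the pairs $(g_0,h)$ with given $P$ form a single orbit under conjugation. The stabilizer consists of scalars, since it preserves the line spanned by the cyclic vector $e$ in the proof of the lemma. For fixed $h$ there are thus $|Z|/(q-1)$ choices of $(g_0,g_1)$, and equally many of $(g_2,g_3)$. There are $|G|/|Z|$ choices of $h$, and the formula follows from Theorem~\ref{thm:B}.
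\end{proof}

When $p$ divides $q-1$, the Sylow $p$-subgroups in this example have rank $n$.

\subsection{Coxeter groups} Let $p$ be odd, and let $W$ be a finite Coxeter group of rank $n$ with Coxeter element $c$. Let $N_p(W)$ be the number of factorizations of $c$ into $n$ reflections with all partial products $p$-regular. If $W$ is irreducible with Coxeter number $h$ and has abelian Sylow $p$-subgroups, then by Theorem~\ref{thm:A} the weighted number of tame $W$-covers with $n$ generic reflection branch points and Coxeter monodromy at $\infty$ is $N_p(W)/h$. Without the condition on partial products, the number of factorizations is $N(W)=n!\,h^n/|W|$, and it satisfies a recursion due to Deligne~\cite{Del,Rea}. His argument adapts as follows.

\begin{proposition}
If $W_1$ and $W_2$ have ranks $n_1$ and $n_2$, then $N_p(W_1\times W_2)=\binom{n_1+n_2}{n_1}N_p(W_1)N_p(W_2)$. If $W$ is irreducible with simple reflections $S$, then
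\[
N_p(W)=\begin{cases}\dfrac h2\displaystyle\sum_{s\in S}N_p(W_{S\setminus\{s\}})&\text{if }p\nmid h,\\[2mm] 0&\text{if }p\mid h.\end{cases}
\]
\end{proposition}

\begin{proof}
A factorization in a product is a shuffle of factorizations in the factors, and an element of a product is $p$-regular exactly when both components are. For irreducible $W$ and any class function $\psi$, one has
\[
\sum_{t}\psi(ct)=\frac h2\sum_{s\in S}\psi(c_s),
\]
where $t$ runs over the reflections and $c_s$ is a Coxeter element of $W_{S\setminus\{s\}}$. This is the identity underlying Deligne's recursion, and comes from the description of the orbits of $c$ on the reflections; see~\cite{Rea}. Take $\psi(w)$ to be the number of factorizations of $w$ into $n-1$ reflections with $p$-regular partial products. All factorizations of $c_s$ of this length lie in $W_{S\setminus\{s\}}$. The last partial product $c$ has order $h$, which gives the two cases.
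\end{proof}

\begin{example}
For $p=5$ we have $N_5(A_4)=0$. The recursion gives $N_5(A_5)=546$ and $N_5(D_5)=1048$, and then
\[
N_5(E_6)=6\,(2\cdot1048+2\cdot0+270+546)=17472.
\]
The table lists all exceptional types of rank at least $3$ and all odd primes dividing $|W|$ but not $h$. Hypothesis \eqref{eq:hyp} holds in each case.
\[
\begin{array}{c|ccccc}
W&H_3&E_6&E_7&E_7&E_8\\
p&3&5&5&7&7\\ \hline
N(W)&50&41472&1062882&1062882&37968750\\
N_p(W)&35&17472&333882&911619&28892970
\end{array}
\]
\end{example}

\subsection{A nonabelian Sylow subgroup}\label{sec:counter} Let $p=2$ and $G=\SL_2(\FF_3)$. The Sylow $2$-subgroup is the quaternion group, which is normal of index $3$. The transvections form two mutually inverse classes $C_+$ and $C_-$ of size $4$. We count the tuples of product $1$ with $2$-regular partial products, for two orderings of the same classes.

For $(C_+,C_-,C_+,C_-)$, the element $g_0g_1$ lies in the quaternion group, so it must be trivial. There are $16$ such tuples. For $(C_+,C_+,C_-,C_-)$, the product of two distinct elements of the same class has order $6$. This forces $g_0=g_1=g_2^{-1}=g_3^{-1}$, and there are $4$ such tuples.

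The branch points are generic, so the $p$-Hurwitz number is symmetric in the classes. The conclusions of Theorems~\ref{thm:A} and~\ref{thm:B} therefore fail for this group.

\end{document}
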